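\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem*{defin}{Definition}
\newtheorem*{rem}{Remark}

\newcounter{mysubs}[section]
\renewcommand{\themysubs}{\thesection.\arabic{mysubs}}
\newcommand{\mysubs}{\par\refstepcounter{mysubs}%
\addvspace{\baselineskip}\noindent\textbf{\themysubs} }

\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ot}{\otimes}
\newcommand{\copr}{\varDelta}
\newcommand{\eps}{\varepsilon}
\newcommand{\paar}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\re}{Re}

\title{Nichols algebras of diagonal type:\\ Classification by growth}
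\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Over any field and in any rank, a Nichols algebra of diagonal type with
connected diagram is shown to have polynomial, intermediate or exponential
growth according as its root system is finite, affine or neither.
\end{abstract}

\section{Introduction}

Let $k$ be a field, $V$ a finite dimensional braided vector space of
diagonal type over $k$, and $\cB(V)$ its Nichols algebra. For $\dim V=2$
and characteristic zero, Heckenberger \cite{H04} listed all $V$ for which
$\cB(V)$ is finite dimensional. We drop the restrictions on the rank and
on the field, and answer the following wider question.

\addvspace{\baselineskip}

\textsc{Question.} When is the growth of $\cB(V)$ polynomial, when is it
intermediate, and when is it exponential?

\addvspace{\baselineskip}

Earlier work concerns the polynomial case. The finite root systems were
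classified in \cite{H09} for characteristic zero; for positive
characteristic see \cite{WH,LYQW}. Andruskiewitsch, Angiono and
Heckenberger conjectured that finite Gelfand--Kirillov dimension forces the
root system to be finite, and proved this in rank two and for affine Cartan
type \cite{AAH}. Angiono and Garc\'{\i}a Iglesias \cite{AG} settled all
ranks, using the classification and computer calculations. These results,
like the equivalence with the Noetherian property in \cite{AHV}, assume
characteristic zero, and they do not distinguish intermediate from
exponential growth. Cuntz \cite{Cu} listed the complex rank two braidings
with affine Weyl groupoid. The model for our theorem is the growth
trichotomy for Kac--Moody algebras \cite{Kac}.

Our proof uses no classification. A Casimir operator confines the exponents
of the reciprocal Hilbert series to a quadric. This yields linear relations
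between the twists of that series by roots of unity. If the growth is
subexponential, the twists have no zeros in the unit polydisc, and the
Wronskian method of Nevanlinna and Cartan \cite{Ca} applies. It bounds the
root multiplicities. Moreover, a hyperbolic symmetry of the root system
cancels the usual logarithmic error term of the method, which leads to a
contradiction.

Section \ref{s-roots} fixes the notation, and Section \ref{s-main} states
the result. The analytic estimates are derived in Section \ref{s-relations}.
Section \ref{s-affine} treats the affine case. In the last section
everything else is excluded in four steps.

\section{Nichols algebras and root systems}
\label{s-roots}

Let $x_1,\dots,x_\theta$ be a basis of $V$ with braiding
$x_i\ot x_j\mapsto q_{ij}x_j\ot x_i$. The algebra $B:=\cB(V)$ is
$\NN_0^\theta$-graded, with $\deg x_i=\alpha_i$ the standard basis vectors.
Its coproduct is denoted by $\copr$. Let $\chi$ be the bicharacter with
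$\chi(\alpha_i,\alpha_j)=q_{ij}$, and put
\[
q(\nu):=\chi(\nu,\nu),\qquad
\paar{\mu}{\nu}:=\chi(\mu,\nu)\chi(\nu,\mu),\qquad
|\nu|:=\textstyle\sum_i\nu_i .
\]
We call $|\nu|$ the height, and allow homogeneous elements in place of their
degrees. The \emph{diagram} of $V$ has vertices labelled $q_{ii}$, and an
edge labelled $q_{ij}q_{ji}$ whenever $i\ne j$ and this scalar is not $1$.
Let $A\subset k^\times$ be the group generated by the labels. Put
\[
H(t):=\sum_\nu(\dim B_\nu)\,t^\nu,\qquad
d(n):=\sum_{|\nu|\le n}\dim B_\nu,\qquad (n)_q:=1+q+\dots+q^{n-1}.
\]
The letter $C$ denotes positive constants, which may change from line to line.

We use two known facts, valid over any field.

\emph{Roots} \cite{Kh,HS}. Let $N_\beta\in\NN\cup\{\infty\}$ be the least
$n\ge2$ with $(n)_{q(\beta)}=0$. There are unique $m_\beta\in\NN_0$ with
\begin{equation}\label{e-PBW}
H(t)=\prod_{0\ne\beta\in\NN_0^\theta}
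\big(1+t^\beta+\dots+t^{(N_\beta-1)\beta}\big)^{m_\beta}.
\end{equation}
Put $\Phi_+:=\{\beta\mid m_\beta>0\}$, $\Phi:=\Phi_+\cup-\Phi_+$, and
$m_{-\beta}:=m_\beta$. The series $H$ depends only on the diagram and is the
product of the series of its components. The series of a subdiagram is
obtained by setting the other variables to zero; see \cite{AS}.

\emph{Reflections} \cite{H06,AHS,HS}. Suppose that for some $i$ all numbers
\[
n_{ij}:=\min\{n\in\NN_0\mid (n+1)_{q_{ii}}(1-q_{ii}^nq_{ij}q_{ji})=0\},
\qquad j\ne i,
\]
exist. The reflection at $i$ replaces the standard basis by
$\beta_i=-\alpha_i$, $\beta_j=\alpha_j+n_{ij}\alpha_i$, and is involutive.
The Nichols algebra with braiding matrix $(\chi(\beta_j,\beta_l))$ and
generators of degrees $\beta_j$ has the same set $\Phi$ of roots, with the
same multiplicities.

\addvspace{\baselineskip}

The ordered bases reached by successive reflections are called
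\emph{bases}, and their members are the \emph{real roots}. A real root has
multiplicity one, and no other root is a positive multiple of it. Each base
has a diagram, which is connected if that of $V$ is. We say that $V$
\emph{admits all reflections} if every base can be reflected at every
vertex. In that case the \emph{chamber} of a base is the cone of those
$y\in(\RR^\theta)^*$ which are nonnegative on it, and the \emph{Tits cone}
$\Omega$ is the union of all chambers. The next lemma is standard, see
\cite{CMW}.

\begin{lemma}\label{l-tits}
Suppose that $V$ admits all reflections. Then $\Omega$ is convex. A point
$y\in\Omega$ is interior if and only if only finitely many roots vanish at
$y$, and then these roots are real. The chambers are locally finite in the
interior of $\Omega$.
\end{lemma}

\begin{proof}
Reflecting at a member of a base on which $y$ is negative lowers by one the
number of positive roots on which $y$ is negative. Hence $y\in\Omega$ if and
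only if this number is finite, and $\Omega$ is convex.

Let $y$ lie in the chamber of a base, let $J$ be the set of its members
vanishing at $y$, and let $y_0$ be positive on the base. The roots vanishing
at $y$ form the set $\Phi\cap\ZZ J$. If it is infinite, then
$y-\eps y_0\notin\Omega$ for all $\eps>0$. If it is finite, then reflections
within $J$ produce finitely many bases, and by the above procedure their
chambers cover a neighbourhood of $y$. Distinct chambers have disjoint
interiors, so no other chamber meets this neighbourhood. For
$y-\eps y_0$ the procedure passes through all roots in $\ZZ J$, up to sign.
\end{proof}

Let $\Gamma\subset\mathrm{GL}(\ZZ^\theta)$ be the group of maps preserving
$q$ and the set of bases. It preserves $\Phi$ and the multiplicities. If two
bases have the same diagram, the map sending one to the other lies in
$\Gamma$.

\begin{defin}
Let the diagram of $V$ be connected. We call $V$ \emph{finite} if $\Phi$ is
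finite. Following \cite{Cu,CMW}, we call $V$ \emph{affine} if it admits all
reflections and $\Omega=\{0\}\cup\{y\mid y(\delta)>0\}$ for some
$\delta\ne0$.
\end{defin}

\section{The main result}
\label{s-main}

\begin{thm}\label{t-main}
Let $V$ be a finite dimensional braided vector space of diagonal type with
connected diagram over an arbitrary field. Then exactly one of the following
holds.
\begin{enumerate}
\item $V$ is finite, and $d(n)$ is bounded by a polynomial.
\item $V$ is affine, and there are $c,C>0$ such that
\[
\exp(c\,n^{1/2})\le d(n)\le\exp(C\,n^{2/3})\qquad\text{for all }n\ge1 .
\]
\item $V$ is neither finite nor affine, and there is $c>1$ such that
$d(n)\ge c^n$ for all $n$.
\end{enumerate}
\end{thm}

Passing to connected components one obtains the conjecture of \cite{AAH} in
every characteristic, in a stronger form.

\begin{cor}\label{c-gap}
For finite dimensional $V$ of diagonal type over any field, the following
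are equivalent:
(i) $\Phi$ is finite;
(ii) $\cB(V)$ has finite Gelfand--Kirillov dimension;
(iii) $\liminf_n n^{-1/2}\log d(n)=0$.
\end{cor}

\begin{rem}
1. Let $k=\CC$ and $\theta=2$. The connected diagrams of subexponential
growth are then exactly those in the rank two table of \cite{H09} and the
affine ones listed in \cite{Cu}. If all labels are roots of unity and
$q_{11},q_{22}\ne1$, then (iii) alone implies $\dim\cB(V)<\infty$, and hence
the conclusion of the main theorem of \cite{H04}. Indeed, all roots are
then real, and $q(\beta)=1$ at a vertex with a neighbour would violate (A1)
below.

2. The exponent $1/2$ in (iii) is optimal. For the positive part of
$U_q(\widehat{\mathfrak{sl}}_2)$ with generic $q$ all multiplicities are
one, and $\log d(n)$ has order $n^{1/2}$. We do not decide whether $2/3$ can
be lowered to $1/2$ for every affine $V$.
\end{rem}

\section{Linear relations for the Hilbert series}
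\label{s-relations}

Since $d(m+n)\le d(m)d(n)$, either $d(n)\ge c^n$ for some $c>1$ and all $n$,
or
\begin{equation*}\tag{A0}
\lim_{n\to\infty}d(n)^{1/n}=1 .
\end{equation*}
By (\ref{e-PBW}), condition (A0) means that
$\sum_{\beta\in\Phi_+}m_\beta r^{|\beta|}<\infty$ for all $0<r<1$. Hence it
passes to reflections and to subdiagrams. Put $R:=1/H$ and write
$\log H=\sum_\nu c_\nu t^\nu$.

\mysubs
We begin with a version of the Casimir argument used for the Weyl--Kac
formula \cite{Kac}. Put $Q(\nu):=q(\nu)\prod_iq_{ii}^{-\nu_i}$.

\begin{lemma}\label{l-casimir}
If $t^\nu$ occurs in $R$, then $Q(\nu)=1$.
\end{lemma}

\begin{proof}
Let $U=B\#k\ZZ^\theta$, where the group element $g_\mu$ acts on $B_\nu$ by
$\chi(\mu,\nu)$. Consider $\NN_0^\theta$-graded Yetter--Drinfel'd modules $X$
over $U$ with finite dimensional components, such that on $X_\nu$ the
element $g_\mu$ acts by $\chi(\mu,\nu)$ and the part of the coaction lying in
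$k\ZZ^\theta\ot X$ is $x\mapsto g_\nu\ot x$.

The map $u(x)=S(x_{(-1)})x_{(0)}$ satisfies $u(ax)=S^2(a)u(x)$ for $a\in U$,
and $S^2(x_i)=q_{ii}^{-1}x_i$. Hence the operator $\omega$ given on $X_\nu$
by $\prod_iq_{ii}^{\nu_i}\,u$ commutes with the action of $U$. It also
commutes with all morphisms. If $v\in X_\nu$ has minimal height, then its
coaction is $g_\nu\ot v$, so $\omega(v)=Q(\nu)^{-1}v$. The induced module
$X(\nu)=U\ot_{k\ZZ^\theta}kv$, with coaction
\[
a\ot v\mapsto a_{(1)}g_\nu S(a_{(3)})\ot(a_{(2)}\ot v),
\]
is of the same kind and maps to $X$. Its Hilbert series is $t^\nu H$, and
$\omega$ acts on it by $Q(\nu)^{-1}$.

Suppose that $\omega=\mathrm{id}$ on $X$. A homogeneous basis of the part of
minimal height gives a morphism $\bigoplus X(\nu)\to X$ with all $Q(\nu)=1$.
Its kernel and cokernel satisfy $\omega=\mathrm{id}$ and begin in greater
height. By iteration, the Hilbert series of $X$ is
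$H\sum_{Q(\nu)=1}r_\nu t^\nu$ with $r_\nu\in\ZZ$. Now take $X=k$.
\end{proof}

\mysubs
Fix $M\ge2$, and let $G$ be the group of complex characters of
$(\ZZ/M)^\theta$. For $\zeta\in G$ and $F=\sum f_\nu t^\nu$ put
$F^\zeta:=\sum\zeta(\nu)f_\nu t^\nu$. A \emph{circuit} is a minimal subset
$Z\subset G$ such that the series $R^\zeta$, $\zeta\in Z$, are linearly
dependent over $\CC$. Since $R=1-t_1-\dots-t_\theta+\cdots$, a circuit has at
least three elements.

Call $\nu$ \emph{radical} if $\paar{\nu}{\alpha_i}$ is an $M$th power in $A$
for all $i$. The radical vectors form a subgroup. If the diagram is connected
and $\theta\ge2$, then no $\alpha_i$ is radical for sufficiently divisible
$M$, because $A$ is finitely generated. In that situation we always choose
such an $M$.

\begin{lemma}\label{l-circuit}
If $\nu$ is not radical, then $\zeta\mapsto\zeta(\nu)$ is nonconstant on
some circuit.
\end{lemma}

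\begin{proof}
Let $\Sigma\subset(\ZZ/M)^\theta$ be the set of classes of exponents of $R$.
One has $\sum p_\zeta R^\zeta=0$ if and only if the function
$\sum p_\zeta\zeta$ vanishes on $\Sigma$. The space of relations is spanned by
those supported on circuits. If the claim fails, this space is stable under
$p_\zeta\mapsto p_\zeta\zeta(\nu)$, so $\Sigma+\nu=\Sigma$. As $0$ and
$\alpha_i$ lie in $\Sigma$, so do $\nu$ and $\nu+\alpha_i$. Modulo $M$th
powers, $Q(\mu)$ depends only on the class of $\mu$. By
Lemma~\ref{l-casimir},
$\paar{\nu}{\alpha_i}=Q(\nu+\alpha_i)/Q(\nu)$ is therefore an $M$th power
for all $i$.
\end{proof}

\mysubs\label{ss-wronski}
Assume (A0) for the rest of this section. Then (\ref{e-PBW}) converges in the
open unit polydisc, so $R$ is holomorphic and has no zeros there. Let $P$ be
a holomorphic function of $t_1^M,\dots,t_\theta^M$ without zeros in the
polydisc, with $P(0)=1$, and put $F:=PR$. Fix a circuit
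$\{\zeta_0,\dots,\zeta_s\}$ and put $F_j:=F^{\zeta_j}$,
\begin{equation}\label{e-h}
h_j:=\log(F_j/F_0)=\sum_\nu c_\nu\big(\zeta_0(\nu)-\zeta_j(\nu)\big)t^\nu .
\end{equation}
Any $s$ of the $F_j$ form a basis of their span $E$.

For a linear form $b$, a term $ct^\mu\ne0$ of a series is
\emph{$b$-leading} if $b(\nu)>b(\mu)$ for all other exponents $\nu$.
Gaussian elimination with respect to a generic positive form gives a basis
$E_1,\dots,E_s$ of $E$ and exponents $\mu_1,\dots,\mu_s$ with the following
property. For all forms $a$ in a nonempty open cone, the numbers
$a_i:=a(\alpha_i)$ are positive, the numbers $a(\mu_i)$ are distinct, and
$E_i$ has $a$-leading term $t^{\mu_i}$. Fix an integral $a$ in this cone,
and put
\[
D:=\sum_ia_it_i\frac{\partial}{\partial t_i},\qquad
W:=\det(D^lE_i)_{0\le l<s,\,1\le i\le s},\qquad \kappa:=\binom s2\ge1 .
\]

For $x$ in the unit torus write $x\tau^a:=(x_i\tau^{a_i})_i$. Let
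$\cM_\eps(\varphi)$ be the mean of $\varphi(xe^{-\eps a})$, where $\eps>0$
and $x$ is uniformly distributed either on the whole torus or on a single
circle $\{x'\tau^a\mid|\tau|=1\}$. Each such circle bounds a holomorphic disc
through $0$, and the torus is a union of such circles. Hence
$\cM_\eps(\log|F_j|)=\cM_\eps(\re h_j)=0$. The function
\[
T(\eps):=\cM_\eps\big(\max_j\re h_j\big)
\]
is continuous and nonincreasing, by subharmonicity. Since $h_0=0$, we have
$T\ge0$ and $\cM_\eps(|\re h_j|)\le2T(\eps)$. Finally put
\[
u_\eps:=\max_{j,\;1\le l<s}|\eps^lD^lh_j|^{1/l},\qquad
\Lambda(\eps):=-\cM_\eps(\log|\eps^\kappa W|).
\]

\begin{lemma}\label{l-smt}
The following hold, with $C$ independent of $\eps,\eps_0,\eta,L$ and of the
circle.
\begin{enumerate}
\item $T(\eps)\le\kappa\,\cM_\eps(\log u_\eps)+\Lambda(\eps)+C$.
\item $\cM_\eps(u_\eps)\le C(\eps/\eta)(1+T(\eps-\eta))$ for $0<\eta<\eps$.
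\item If $L\ge0$ and $\Lambda\le L$ on $[\eps_0/2,\eps_0]$, then
$T(\eps_0)\le2L+C$.
\item Let $W$ have $b$-leading term $ct^\mu$, with $b$ integral. If $b=a$,
or if the mean is over the torus, then
$\cM_\eps(\log|W|)\ge\log|c|-\eps a(\mu)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The Wronskian of the $F_i$ with $i\ne j$ is a nonzero constant multiple
of $W$. It equals $\prod_{i\ne j}F_i$ times $\det(e^{-h_i}D^le^{h_i})$. This
determinant is a polynomial of weight $\kappa$ in the $D^lh_i$, where
$D^lh_i$ has weight $l$. Thus
\[
|\eps^\kappa W|\,\max_j|F_j|\le C\,u_\eps^\kappa\prod_{i=0}^s|F_i| .
\]
Take logarithms and means.

(2) For $\varphi(z)=h_j(xe^{-za})$, Schwarz's formula bounds
$|\varphi^{(l)}(\eps)|$ by $2\,l!\,\eta^{-l}$ times the mean of
$|\re\varphi|$ on $|z-\eps|=\eta$. Averaging over $x$ gives
$\cM_\eps(|D^lh_j|)\le4\,l!\,\eta^{-l}T(\eps-\eta)$. Now use the concavity
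of the $l$th root.

(3) Put $\eta(\eps):=\eps_0/(4+4T(\eps))$. There is
$\eps\in[\eps_0/2,\eps_0]$ with $1+T(\eps-\eta(\eps))\le2(1+T(\eps))$.
Otherwise, starting from $\eps_0$, the steps $\eps\mapsto\eps-\eta(\eps)$
would double $1+T$ each time. They would have lengths at most
$\eps_0/4,\eps_0/8,\dots$, so $T$ would be unbounded on the interval.
For such an $\eps$, parts (1) and (2) and the concavity of the logarithm give
$T(\eps)\le2\kappa\log(1+T(\eps))+L+C$. Hence
$T(\eps_0)\le T(\eps)\le2L+C$.

(4) The function $\tau\mapsto\tau^{-b(\mu)}W(xe^{-\eps a}\tau^b)$ is a power
series converging absolutely for $|\tau|\le1$. Its constant term has modulus
$|c|e^{-\eps a(\mu)}$. Apply Jensen's inequality and average over $x$.
\end{proof}

\mysubs
The first application bounds the multiplicities.

\begin{prop}\label{p-count}
Assume (A0). The sum of $c_\nu^2$ over all nonradical $\nu$ with
$|\nu|\le n$ is $O(n\log^2n)$.
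\end{prop}

\begin{proof}
Take $P=1$ and means over circles. The $a$-leading term of $W$ is
$\prod_{i<j}a(\mu_j-\mu_i)\,t^{\mu_1+\dots+\mu_s}$. By
Lemma~\ref{l-smt}(4) and (3), $T(\eps)\le C\log(2/\eps)$ for $\eps\le1$,
uniformly in the circle. The $n$th Taylor coefficient of
$\tau\mapsto h_j(x\tau^a)$ has modulus at most $4e^{n\eps}T(\eps)$. Take
$\eps=1/n$ and apply Parseval's formula in $x$. By (\ref{e-h}),
\[
\sum_{a(\nu)=n}c_\nu^2\,|\zeta_0(\nu)-\zeta_j(\nu)|^2\le C\log^2(2n).
\]
There are finitely many circuits, so Lemma~\ref{l-circuit} gives the claim.
\end{proof}

\mysubs
Call $w\in\Gamma$ \emph{hyperbolic} if it is diagonalizable with eigenvalues
$\lambda,\lambda^{-1},1,\dots,1$, where $\lambda>1$. Its \emph{direction} is
a linear form $v\ne0$ with $v\circ w=\lambda v$.

\begin{prop}\label{p-hyp}
Assume (A0). Let $V$ be connected with $\theta\ge2$, admit all reflections,
and have only finitely many diagrams among its bases. Then there is a finite
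set $Y\subset\ZZ^\theta\setminus\{0\}$ such that the direction of every
hyperbolic element of $\Gamma$ vanishes at some element of $Y$.
\end{prop}

\begin{proof}
The numbers $N_\beta$ with $\beta$ real take finitely many values. Choose $M$
divisible by the finite ones. By Lemma~\ref{l-circuit} a circuit exists. In
\ref{ss-wronski} take means over the torus, and take
$P:=\prod(1-t^{M\beta})$, the product over the positive real roots. A real
root $\beta$ then contributes to $F$ the factor $\varphi_\beta(t^\beta)$,
where
\[
\varphi_\beta(z)=(1-z)(1-z^M)/(1-z^{N_\beta}),\qquad z^\infty:=0 .
\]
This is a polynomial, say of degree $e_\beta$, and
$\varphi_\beta(z)=\pm z^{e_\beta}\varphi_\beta(z^{-1})$.

Put $Y:=\{\mu_j-\mu_i\mid i\ne j\}$. Suppose that $w$ is hyperbolic and that
its direction $v$ has no zero in $Y$. Replacing $w$ by a power, we may assume
that $w\equiv\mathrm{id}$ modulo $M$. Choose $a$ in its open cone such that
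$\lambda^{-n}a\circ w^n$ tends to a nonzero multiple of $v$.

The set $w\Phi_+$ arises from $\Phi_+$ by changing the signs of finitely many
real roots $\beta$. Let $\rho$ be the sum of the corresponding
$e_\beta\beta$, and let $\Psi$ be the substitution
$t^\nu\mapsto t^{\rho+w\nu}$. The product formula for $F$ gives
$\Psi F=\pm F$. Therefore $\Psi$ multiplies each $F_j$ by a root of unity,
and it acts on $E$ with a determinant of modulus one. So, up to a factor of
modulus one, $W$ is the Wronskian of the series $\Psi^nE_i$.

Put $\rho_n:=\rho+w\rho+\dots+w^{n-1}\rho$ and $b:=a\circ w^{-n}$. Then
$\Psi^nE_i$ has $b$-leading term $t^{\rho_n+w^n\mu_i}$. For large $n$ it
follows that $W$ has a $b$-leading term $ct^\mu$ with
\[
|c|=\prod_{i<j}|a(w^n(\mu_j-\mu_i))|\ge C^{-1}\lambda^{\kappa n},\qquad
a(\mu)=s\,a(\rho_n)+\sum_ia(w^n\mu_i)\le C\lambda^n .
\]
By Lemma~\ref{l-smt}(4), $\Lambda\le C$ on $[\lambda^{-n}/2,\lambda^{-n}]$
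for all large $n$. By Lemma~\ref{l-smt}(3), $T$ is bounded.

Hence, for almost all $x$, the real part of $\tau\mapsto h_j(x\tau^a)$ has
bounded $L^1$-means. Such a function is a difference of two holomorphic
functions with positive real part. By Fatou's theorem it has finite
nontangential limits almost everywhere. Cauchy's estimates and Fubini's
theorem now show that $u_\eps(xe^{-\eps a})\to0$ as $\eps\to0$, for almost
all $x$. Since $\cM_\eps(u_\eps)\le C$ by Lemma~\ref{l-smt}(2), we get
$\cM_\eps(\log u_\eps)\to-\infty$. For $\eps=\lambda^{-n}$ this contradicts
Lemma~\ref{l-smt}(1), because $T\ge0$.
\end{proof}

\section{Affine root systems}
\label{s-affine}

Condition (A0) is not assumed in this section.

\mysubs
\begin{lemma}\label{l-diagrams}
Let $V$ admit all reflections. Suppose that $\theta=2$, or that every
connected rank two subdiagram of every base is finite or affine. Then the
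bases have only finitely many diagrams.
\end{lemma}

\begin{proof}
The group $A$ is finitely generated, so it suffices to show that each
homomorphism $\varphi:A\to\ZZ$ is bounded on the labels. Put
$(\mu,\nu):=\varphi(\paar{\mu}{\nu})$, so that
$(\nu,\nu)=2\varphi(q(\nu))$.

Let $\beta_i$ be a member of a base with $(\beta_i,\beta_i)\ne0$. Then
$q(\beta_i)$ is not a root of unity, so
$\paar{\beta_i}{\beta_j}=q(\beta_i)^{-n_{ij}}$. Hence $(\beta_i,\beta_i)$
divides $2(\beta_i,\nu)$ for all $\nu$. Modulo the kernel of the form write
$\beta_i=l\gamma$ with $\gamma$ primitive, and let $e$ be the absolute value
of the discriminant of the quotient lattice. Some $\nu$ satisfies
$(\gamma,\nu)=e$. Thus $l(\gamma,\gamma)$ divides $2e$, and
$|(\beta_i,\beta_i)|\le4e^2$. So $(\beta,\beta)$ is bounded on real roots.

Now let $(\beta_i,\beta_j)\ne0$ with $i\ne j$, so that $n_{ij}\ge1$. If
$(\beta_i,\beta_i)=0$, the real root $\beta_j+n_{ij}\beta_i$ has norm
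$(\beta_j,\beta_j)+2n_{ij}(\beta_i,\beta_j)$, which bounds
$(\beta_i,\beta_j)$. If both norms are nonzero, the pair is of Cartan type,
and its reflections do not change its diagram. This settles $\theta=2$.
Otherwise the pair is finite or affine, so $n_{ij}n_{ji}\le4$ by the theory
of rank two Weyl groups. Then
$(\beta_i,\beta_j)^2\le|(\beta_i,\beta_i)(\beta_j,\beta_j)|$.
\end{proof}

The congruence argument in the next proof is modelled on one for geodesic
hypersurfaces \cite{Mi}.

\begin{lemma}\label{l-affine}
Let $V$ be affine. Then $\delta$ can be chosen in $\NN^\theta$. The real
roots are the roots outside $\RR\delta$, and they lie on finitely many lines
parallel to $\delta$. Each real root is moved by some \emph{translation},
that is, by an element of $\Gamma$ of the form
$\nu\mapsto\nu+\ell(\nu)\delta$ with $\ell(\delta)=0$.
\end{lemma}

\begin{proof}
All nonzero points of $\Omega$ are interior. By Lemma~\ref{l-tits}, proper
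subdiagrams of bases have finitely many roots, and the roots outside
$\RR\delta$ are real. Real roots vanish at nonzero points of $\Omega$, so they
are not in $\RR\delta$. All coordinates of $\delta$ are positive. By
Lemma~\ref{l-diagrams}, $\Gamma$ has finitely many orbits on the bases.

Hence $\Gamma$ has finitely many orbits on the pairs of distinct roots with a
common zero in the interior of $\Omega$. Choose $r\ge3$ such that no such pair
is congruent modulo $r$. Let $\Gamma'\subset\Gamma$ be the subgroup of elements
congruent to the identity modulo $r$. It has finite index, and it is torsion
free by Minkowski's lemma.

Let $w\in\Gamma'$. Then $w\delta=\lambda\delta$ with $\lambda>0$. For a real
root $\alpha$, either $w\alpha=\alpha$, or $\alpha$ and $w\alpha$ have no
common zero $y$ with $y(\delta)>0$. In both cases
$w\alpha\in\RR\alpha+\RR\delta$. So all real roots are eigenvectors of $w$ on
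$\RR^\theta/\RR\delta$, and $w$ acts there by a scalar $\lambda'$. This is
clear for $\theta=2$. For $\theta\ge3$ use the real roots $\alpha_i$,
$\alpha_j$, $\alpha_i+\alpha_j$ for each edge of the diagram.

If $\lambda'\ne\lambda$, the form vanishing on the $\lambda'$-eigenspace
spans a $w$-stable ray in the interior of $\Omega$. Then $w$ permutes the
finitely many bases whose chambers contain this ray. So $w$ has finite order
and is the identity, a contradiction. Thus $\lambda'=\lambda$, and
$\det w=\pm1$ gives $\lambda=1$. Hence $\Gamma'$ consists of translations. It
has finitely many orbits on the real roots, which gives the finitely many
lines.

If $\Gamma'$ fixed a real root $\alpha$, the function $y(\alpha)/y(\delta)$
would be $\Gamma'$-invariant. It is bounded on each chamber, so it would be
bounded on $\Omega\setminus\{0\}$, which is false. In particular
$\Gamma'\ne1$, so $\delta$ is proportional to an integral vector.
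\end{proof}

\mysubs
For the upper bound we factor $B$ by slopes. Subalgebras of this kind were
used in \cite{GH,AAH}. Let $\succ$ be a total order on $\ZZ^\theta$ compatible
with addition, and put
\[
B^\succ:=\{x\mid\copr x\in B_{\succeq0}\ot B\},\qquad
B^\prec:=\{x\mid\copr x\in B\ot B_{\preceq0}\}.
\]
Here the subscripts restrict the degrees. These are graded subalgebras, with
$\copr B^\succ\subset B^\succ\ot B$ and $\copr B^\prec\subset B\ot B^\prec$.
The \emph{top} of a homogeneous element $x\ne0$ is the nonzero component of
$\copr x$ whose right factor has the largest degree.

\begin{lemma}\label{l-factor}
Multiplication $B^\prec\ot B^\succ\to B$ is bijective. The Hilbert series of
$B^\succ$ is the product of the factors in (\ref{e-PBW}) with $\beta\succ0$.
If a graded subalgebra $K\supset B^\succ$ satisfies $\copr K\subset K\ot B$,
then $K=(K\cap B^\prec)\ot B^\succ$. If $K\supset B^\prec$ and
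$\copr K\subset B\ot K$, then $K=B^\prec\ot(K\cap B^\succ)$.
\end{lemma}

\begin{proof}
For homogeneous $v\in B^\prec$ and $u\in B^\succ$, the component of
$\copr(vu)$ with right degree $\deg u$ is $v\ot u$, and no larger right degree
occurs. This gives injectivity. By coassociativity and maximality, the top of
any $x$ lies in $B^\prec\ot B^\succ$. Subtracting its product from $x$ lowers
the right degree of the top. Only finitely many degrees can occur, so
multiplication is surjective. The same descent works inside $K$. Finally,
nonconstant terms have degrees $\succ0$ in $B^\succ$ and $\prec0$ in
$B^\prec$, so the Hilbert series are found by taking logarithms.
\end{proof}

\begin{prop}\label{p-affine}
If $V$ is affine, then $\exp(c\,n^{1/2})\le d(n)\le\exp(C\,n^{2/3})$.
\end{prop}

\begin{proof}
By Lemma~\ref{l-affine}, $\Phi_+$ contains an infinite arithmetic progression.
Subsets of its first $m$ terms give $2^m$ monomials of height $O(m^2)$ in
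(\ref{e-PBW}). This is the lower bound, as in \cite{AAH}.

Choose a linear map $f:\ZZ^\theta\to\ZZ$ with $f(\delta)=0$ which vanishes on
no real root. Let $\succ_\pm$ compare vectors first by $f$, then by
$\pm|\cdot|$, and then lexicographically. Put
\[
K_>:=B^{\succ_-},\qquad K_<:=B^{\prec_+},\qquad
K_0:=B^{\succ_+}\cap B^{\prec_-}.
\]
On their components of positive height, $f$ is positive, negative and zero,
respectively. By Lemma~\ref{l-factor},
\[
B^{\succ_+}=K_0\ot K_>,\qquad B^{\prec_-}=K_<\ot K_0,\qquad
B=K_<\ot K_0\ot K_> .
\]
The Hilbert series of $K_>$ and $K_<$ involve only real roots. So it is $K_0$
which has to be estimated.

\emph{Step 1. The algebra $K_>$ has a set of homogeneous generators with at
most one element in each degree, and these degrees are multiples of real
roots.} Fix $\nu\in\NN_0^\theta$ with $f(\nu)>0$, and a positive form $a$ whose
values $a(\alpha_i)$ are linearly independent over $\QQ$. The form
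$f':=f-f(\nu)a(\nu)^{-1}a$ vanishes exactly on the lattice points of
$\QQ\nu$. Apply Lemma~\ref{l-factor} to the two orders built from $f'$. This
gives $K_>=K'\ot K''\ot K'''$, where $f'$ is negative, zero and positive on the
nonconstant parts of the three factors. In degree $\nu$, therefore, $K_>$ is
spanned by $K''_\nu$ and by products of elements of smaller height. The Hilbert
series of $K''$ is $1$, or the factor of the single positive real root in
$\QQ\nu$. This proves the claim, and the same holds for $K_<$. In particular,
for each fixed value of $f$ there are $O(1)$ generators of each height.

\emph{Step 2. Commutation rules.} Let $h\in K_0$, $u\in K_>$, $v\in K_<$ be
homogeneous, and let $K_0^{<h}$ be the part of $K_0$ of height less than $|h|$.
We claim that
\begin{equation}\label{e-comm}
uh\in\chi(u,h)hu+K_0^{<h}K_>,\qquad hv\in\chi(h,v)vh+K_<K_0^{<h}.
\end{equation}
Indeed, $uh-\chi(u,h)hu$ lies in $K_0\ot K_>$. In its coproduct the right
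factors have $f$-value at most $f(u)$. Those attaining this value have height
greater than $|u|$, since the terms $h\ot u$ cancel. Taking the top for
$\succ_-$ gives the first rule. The second follows in the same way with
$\succ_+$. By induction on $|h|$, the first rule also gives
$hu\in k^\times uh+K_>K_0^{<h}$. All error terms have the same $f$-value as the
main term.

Let $\pi:B\to K_0$ be the projection which applies the counit to $K_<$ and
$K_>$. By these rules it is a $K_0$-bimodule map, and
\begin{equation}\label{e-pi}
\pi(uB)\subset\pi(uK_<)K_0,\qquad \pi(Bv)\subset K_0\,\pi(K_>v).
\end{equation}
Note that $\pi(uv)=0$ unless $f(u)=-f(v)$. For $s\ge1$ let $L_s$ be the span
of all $\pi(uv)$ with $f(u)=-f(v)=s$. For such $u,v$ the rules give
\begin{equation}\label{e-normal}
h\,\pi(uv)\in k^\times\pi(uv)\,h+
\big(\text{part of $L_s$ of height}>|u|+|v|\big)K_0 .
\end{equation}
Hence $J_s:=(L_1+\dots+L_s)K_0$ is an ideal of $K_0$. Put $J_0:=0$.

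\emph{Step 3. Counting.} Each $x_i$ lies in $K_>$ or in $K_<$, and
$\pi(x_iB)=0$ in the second case. Since the $x_i$ generate $B$, (\ref{e-pi})
shows that $K_0/J_s=k$ for $s=\max_if(\alpha_i)$.

Fix $s\ge1$ and let $f(u)=-f(v)=s$. If $u$ or $v$ is a product of two elements
of positive height in its algebra, then $\pi(uv)\in J_{s-1}$ by (\ref{e-pi}).
So $L_s$ is spanned modulo $J_{s-1}$ by the elements $\pi(uv)$ with $u,v$
among the generators of Step 1. There are $O(n)$ of these of height $n$. List
them by increasing height as $\ell_1,\ell_2,\dots$, and put
$I_j:=J_{s-1}+\sum_{i\ge j}\ell_iK_0$. By (\ref{e-normal}) the $I_j$ are
ideals, and $I_j/I_{j+1}$ is spanned by $\ell_j\cdot(K_0/I_{j+1})$. For the
Hilbert series with respect to height this gives, coefficientwise,
\[
H_{K_0/I_{j+1}}(\tau)\le(1-\tau^{|\ell_j|})^{-1}H_{K_0/I_j}(\tau).
\]
Here $I_1=J_s$, and in each height $I_j$ eventually equals $J_{s-1}$.
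Combining the finitely many values of $s$ and including $K_>$ and $K_<$, we get
\[
H(\tau,\dots,\tau)\le\prod_{n\ge1}(1-\tau^n)^{-Cn}.
\]
At $\tau=e^{-\eps}$ the logarithm of the right hand side is $O(\eps^{-2})$.
Thus $\log d(n)\le n\eps+C\eps^{-2}$, and we take $\eps=n^{-1/3}$.
\end{proof}

\section{The classification}

If $\Phi$ is finite, then $d(n)$ is polynomially bounded by (\ref{e-PBW}).
The affine case is Proposition~\ref{p-affine}. It remains to show that a
connected $V$ satisfying (A0) is finite or affine. We use induction on
$\theta$, the case $\theta=1$ being trivial.

\mysubs
First we show that (A0) implies
\begin{equation*}\tag{A1}
\text{$V$ admits all reflections.}
\end{equation*}
Since (A0) passes to reflections and subdiagrams, it suffices to exclude the
case where $\theta=2$ and $n_{12}$ does not exist. Then
$r:=q_{12}q_{21}\ne1$, and all $z_i:=(\ad x_1)^ix_2$ are nonzero. Write
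$B=K\ot k[x_1]$, where $K$ is the algebra of right coinvariants for the
projection onto $k[x_1]$. The $z_i$ form a basis of the part of $K$ of degree
one in $x_2$. Put $e_n:=\dim K_{(n,2)}$. Expanding $\log H$ and $R$ shows that
$c_{(n,2)}=e_n-(n+1)/2$, and that $t_1^nt_2^2$ has coefficient
$1-e_n+e_{n-1}$ in $R$. The multiplicities in these degrees are studied in
\cite{HZ}. We need only a rough bound.

If $q_{11}$ is not a root of unity, then
$Q(n,2)=q_{11}^{n(n-1)}r^{2n}q_{22}^2$ equals $1$ for at most two values of
$n$. Lemma~\ref{l-casimir} gives $e_n=n+O(1)$.

Otherwise $q_{11}=1$ and $k$ has characteristic zero. Then, as in \cite{H04},
\[
\copr z_i=z_i\ot1+\sum_{l=0}^i\binom il(1-r)^{i-l}x_1^{i-l}\ot z_l .
\]
Keep those terms of $\copr(z_iz_j)$ which have degree one in $x_2$ on both
sides, and reduce the left factor modulo $Bx_1$. Writing $X^iY^j$ for
$z_i\ot z_j$, the result is $(1+\sigma)(X^iY^j)$, where
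\[
\sigma(X^iY^j)=q_{22}\big((1-r)X+q_{12}Y\big)^i(q_{21}X)^j .
\]
So $e_n$ is at least the rank of $1+\sigma$ in degree $n$. The linear
substitution in $\sigma$ is not scalar and has eigenvalues $1$ and $-r$. If
$r=-1$, then $\sigma$ has a single Jordan block in degree $n$. If $r\ne-1$,
then $\sigma$ is diagonalizable with eigenvalues $q_{22}(-r)^l$,
$0\le l\le n$, and $-r$ has order at least $3$. Hence $e_n\ge2n/3$.

In all cases $c_{(n,2)}\ge n/6-O(1)$. As $\alpha_1$ is not radical, one of any
two consecutive vectors $(n,2)$ is not radical. This contradicts
Proposition~\ref{p-count}.

\mysubs
By the induction hypothesis, every proper connected subdiagram of a base is
finite or affine. Lemma~\ref{l-diagrams} therefore gives
\begin{equation*}\tag{A2}
\text{the bases have only finitely many diagrams.}
\end{equation*}

\mysubs
Next we prove that
\begin{equation*}\tag{A3}
\text{every proper subdiagram of a base has finitely many roots.}
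\end{equation*}
Suppose not. After changing the base and deleting vertices, we may assume that
the diagram consists of an affine subdiagram $J$ and one more vertex $0$, joined
to some $j\in J$. Let $V_J$ and $\delta$ belong to $J$, and let $\Phi_1$ be the
set of roots in which $\alpha_0$ has coefficient one. For $\mu\in\Phi_1$ one has
$c_\mu=m_\mu\ge1$. We claim the following for $\mu\in\Phi_1$.
\begin{itemize}
\item[(a)] If $\mu\ne\alpha_0$, then $\mu-\alpha_i\in\Phi_1$ for some $i\in J$.
\item[(b)] If $\alpha$ is a real root of $V_J$ with $\paar{\alpha}{\mu}\ne1$,
then $\mu-\alpha$ or $\mu+\alpha$ lies in $\Phi_1$.
\end{itemize}

Let $K$ be the algebra of right coinvariants for the projection
$B\to\cB(V_J)$. It is a left coideal, it is stable under $\ad x_i$ for
$i\in J$, and $B=K\ot\cB(V_J)$. Hence $\dim K_\nu=m_\nu$ whenever $\nu_0=1$.
Take $0\ne u\in K_\mu$. Then $\copr u\in u\ot1+\cB(V_J)\ot K$. Since $B$ is a
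Nichols algebra, the component of $\copr u$ in $V\ot B$ is nonzero, which gives
(a). For (b), reflections within $J$ allow us to assume that $\alpha=\alpha_i$.
If $\mu-\alpha_i\notin\Phi_1$, the component of $\copr((\ad x_i)u)$ in
$x_i\ot B$ is $(1-\paar{\alpha_i}{\mu})\,x_i\ot u\ne0$. So
$\mu+\alpha_i\in\Phi_1$.

By Lemma~\ref{l-affine}, some translation $w$ of $V_J$ moves $\alpha_j$. The
images of the standard base of $V_J$ under the powers of $w$ extend to bases of
$V$, by reflections within $J$. By (A2), two of these extensions have the same
diagram. Thus, after replacing $w$ by a power, it extends to an element of
$\Gamma$ preserving $\Phi_1$. We may assume that $w\alpha_j=\alpha_j+e\delta$
with $e>0$.

The vectors $\alpha_j+ne\delta$, $n\ge0$, are positive real roots of $V_J$. One
has $\paar{\alpha_j+ne\delta}{\alpha_0}\ne1$ for $n=0$, and hence for at least
one of any two consecutive $n$. Put $\mu:=\alpha_0+\alpha_j$. By (b),
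$\mu+ne\delta\in\Phi_1$ for all these $n$. With $\gamma:=w\mu-\mu\in\ZZ J$ we
have
\[
w^l\mu=\mu+l\gamma+\tbinom l2\ell(\gamma)\delta,\qquad l\in\ZZ .
\]
If $\gamma\in\RR\delta$, positivity of all these roots forces $\gamma=0$. Then
$w\alpha_0=\alpha_0-e\delta$ is a root, which is absurd. So
$\gamma\notin\RR\delta$, and the roots $w^l(\mu+ne\delta)$ with
$0\le l\le\sqrt N$ and $0\le n\le N$ are distinct. This gives at least
$C^{-1}N^{3/2}$ elements of $\Phi_1$ of height at most $CN$.

No $\alpha_i$ is radical. By (a), every radical element of $\Phi_1$ therefore
exceeds a nonradical one by some $\alpha_i$. So at least $C^{-1}N^{3/2}$
nonradical elements of $\Phi_1$ have height at most $CN$. This contradicts
Proposition~\ref{p-count}, and (A3) is proved.

\mysubs
Finally, suppose that $\Phi$ is infinite. By (A3) and Lemma~\ref{l-tits}, the
interior of $\Omega$ is the convex set $\Omega^\circ=\Omega\setminus\{0\}$. We
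show that it is a half-space.

Call the extreme rays of the chambers \emph{vertices}. Let $\cF$ be the plane
spanned by two vertices of one chamber. It is the common zero set of
$\theta-2$ members of a base. The sector $\cF\cap\Omega^\circ$ has angle at most
$\pi$, and it is tiled, locally finitely, by two-dimensional faces of chambers.
All vertices are interior, so the sequence of tiles is infinite in both
directions. By (A2), some $w\in\Gamma$ maps one tile to another and preserves
the orientation of $\cF$. It fixes both boundary rays of the sector and acts on
the lattice in $\cF$ by a nontrivial element of $\mathrm{SL}_2(\ZZ)$. It
permutes the finitely many roots vanishing on $\cF$. After passing to a power,
it fixes them, and so acts trivially modulo $\cF$. There are two possibilities.
\begin{itemize}
\item $w$ is unipotent on $\cF$. Then it has only one eigenline there, and the
sector is a half-plane.
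\item $w$ is hyperbolic. Then $\lambda$ is a quadratic irrational, and $\cF$ is
spanned by the direction $v$ and its Galois conjugate. So any integral vector
on which $v$ vanishes is annihilated by all of $\cF$.
\end{itemize}

Let $Y$ be as in Proposition~\ref{p-hyp}. Choose a vertex $\omega$ with as few
zeros in $Y$ as possible, and a chamber containing it. The $\theta-1$ planes
through $\omega$ and another vertex of this chamber span the whole space. If
$\omega$ vanished at some $\mu\in Y$, one of these planes would not annihilate
$\mu$. That plane contains infinitely many vertices, and all but finitely many
of them vanish only at those elements of $Y$ which the whole plane annihilates.
This contradicts the choice of $\omega$. So $\omega$ has no zero in $Y$.

By Proposition~\ref{p-hyp}, the second possibility then occurs for none of the
$\theta-1$ planes. Hence each of them meets $\Omega^\circ$ in a half-plane. The
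boundary lines of these half-planes do not contain $\omega$, so they are
linearly independent. They lie in the closure of $\Omega$, which therefore
contains a hyperplane. As $0\notin\Omega^\circ$, the convex cone $\Omega^\circ$
is an open half-space. Thus $V$ is affine, and Theorem~\ref{t-main} is proved.

\end{document}
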